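\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathcal B}\newcommand{\CC}{\mathcal C}\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}\newcommand{\II}{\mathcal I}\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}\newcommand{\NN}{\mathcal N}\newcommand{\PP}{\mathcal P}
\newcommand{\Ss}{\mathcal S}\newcommand{\TT}{\mathcal T}\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Vect}{\mathrm{Vec}}\newcommand{\sVec}{\mathrm{sVec}}
\newcommand{\one}{\mathbf 1}\newcommand{\ol}{\overline}
\newcommand{\bt}{\boxtimes}\newcommand{\ot}{\otimes}
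\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\FPdim}{FPdim}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cor}{cor}

\begin{document}
\begin{center}
{\Large\bf Anomalies of compact groups and minimal modular extensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $V$ be a strongly rational vertex operator algebra and $G$ a compact Lie group acting on $V$ and on its modules, with the Lie algebra acting through $V_1$. We construct a class $k_V\in H^4(BG,\Z)$ such that, for every finite subgroup $F$ acting faithfully on $V$, the module category $\CC_{V^F}$ is the Deligne product of $\CC_V$ and the Drinfeld center $\ZZ(\Vect_F^{k_V|_F})$. For connected $G$ this class is determined by the level of the currents. For arbitrary $G$, a class in $H^4(BG,\Z)$ arises from a faithful action on a holomorphic vertex operator algebra if and only if it is positive. When $G$ is finite, the algebra can be taken to be a lattice vertex operator algebra, so every twisted Drinfeld double comes from a lattice orbifold. Finally, every minimal modular extension of every symmetric fusion category, Tannakian or not, is the module category of a strongly rational vertex operator algebra.
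\end{abstract}

\section{Introduction}

This paper studies the cohomology class attached to a group action on a vertex operator algebra. Let a finite group $F$ act faithfully on a holomorphic vertex operator algebra $V$. Dong, Ng and Ren \cite{DNR2} proved that $\CC_{V^F}$ is a minimal modular extension of $\Rep(F)$. It is therefore equivalent to $\ZZ(\Vect_F^\alpha)$ for some $\alpha\in H^3(F,\C^\times)\cong H^4(F,\Z)$, as predicted in \cite{DPR}. We call $\alpha$ the anomaly of the action. Their theorem does not say what $\alpha$ is, or which $\alpha$ occur. We compute the anomaly of every finite subgroup of a connected compact group acting through the weight one space. We also determine exactly which anomalies occur, for all compact Lie groups and for all symmetric fusion categories.

The results of \cite{DNR2} assume that $V^F$ is regular. This was proved for solvable groups in \cite{CM}, and it holds for all finite groups by the work of McRae \cite{Mc2} and Riesen \cite{Ri}. So no such assumption appears below.

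Let us describe the results more precisely. Dijkgraaf and Witten \cite{DW} identified the level of a gauge theory with compact gauge group $G$ as a class in $H^4(BG,\Z)$. It has since been expected that the anomalies of all the finite subgroups of a compact symmetry group are restrictions of one such class; see \cite{JF} for this point of view. For a cyclic group the anomaly can be read from the weights of twisted modules, but cyclic subgroups do not detect $H^4(F,\Z)$ in general. Theorem \ref{class} proves the expected statement, and it does not require $V$ to be holomorphic. In particular, if a connected compact group $G$ acts on all $V$-modules through currents of level $k$, then
$$\CC_{V^F}\cong\CC_V\bt\ZZ(\Vect_F^{k|_F})$$
for every finite $F\subset G$ acting faithfully on $V$. This gives the fusion rules and the modular data of $V^F$. For orbifolds of pointed vertex operator algebras see also \cite{GR}. The topological part of our proof is Feshbach's method of stable elements \cite{Fe}.

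Call a class in $H^4(BG,\Z)$ positive if its restriction to a maximal torus is a positive definite quadratic form. For connected groups, Henriques \cite{He} used the positive classes to classify chiral WZW models. Theorem \ref{main} states that, for any compact Lie group $G$, the positive classes are exactly the anomalies of faithful actions of $G$ by currents on holomorphic vertex operator algebras. This includes the torsion classes which mix the identity component with the group of components.

For a finite group every class is positive, and the statement becomes the equality $\MM_v(\EE)=\MM(\EE)$ for $\EE=\Rep(F)$ proposed in \cite{DNR2}. That case is not new. Once orbifolds are known to be regular, it follows from the construction of Evans and Gannon \cite{EG}; see also \cite{A} for holomorphic algebras with prescribed finite automorphism group. Evans and Gannon trivialize a cocycle on a finite extension of $F$ and then gauge the kernel. The same idea appears in \cite{WWW,Ta}, and we use it too. We show in Theorem \ref{lattice} that one can stay among lattice vertex operator algebras. This was proved in \cite[Theorem 8.7]{DNR2} when $\ZZ(\Vect_F^\alpha)$ is pointed.

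A general symmetric fusion category has the form $\Rep(G,z)$, where $G$ is finite and $z$ is central with $z^2=1$. For $z\neq1$ its minimal modular extensions are the fermionic anomalies of $G$, and they need not be Drinfeld centers. For $G=\langle z\rangle$ they were realized by vertex operator superalgebras in \cite{DNR1}. Theorem \ref{super} realizes them for every $(G,z)$. It follows that if one minimal modular extension of a braided fusion category is realized, then all of them are.

We do not settle the general reconstruction problem, or the conjecture on reverse categories \cite[Conjecture 4.1]{DNR2}, for which see \cite{DLRW}.

Sections 2 and 3 collect the facts we need on fusion categories and on vertex operator algebras. Section 4 defines the anomaly of a finite group and treats the gauging of a normal subgroup. The class $k_V$ is constructed in Section 5. Section 6 deals with lattices, Section 7 with the realization of positive classes, and Section 8 with super-Tannakian categories.

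\section{Fusion categories}

Our references are \cite{DGNO,DMNO}. We write $\bt$ for the Deligne product and $\ol\CC$ for $\CC$ with the reverse braiding. Dimension always means Frobenius--Perron dimension. A \emph{minimal modular extension} (MME) of a braided fusion category $\FF$ with M\"uger center $\EE$ is a nondegenerate braided fusion category of dimension $\FPdim(\FF)\FPdim(\EE)$, together with an embedding of $\FF$.

Let $A$ be a connected \'etale algebra in a nondegenerate braided fusion category $\CC$. The category $\CC_A^0$ of local modules is called the \emph{condensation} of $\CC$ by $A$. It is nondegenerate of dimension $\FPdim(\CC)/\FPdim(A)^2$. If $A\subset B$ are two such algebras, then $\CC_B^0\cong(\CC_A^0)_B^0$. There are finitely many connected \'etale algebras in $\CC$ up to isomorphism, and each has a finite automorphism group.

A fusion subcategory $\FF\subset\CC$ gives the connected \'etale algebra $L_\FF=\bigoplus_X X^*\bt X$ in $\ol\CC\bt\CC$, where $X$ runs over the simple objects of $\FF$. If a symmetric fusion category $\EE$ is embedded in nondegenerate categories $\MM$ and $\NN$, we put
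$$\MM\ot_\EE\NN=(\MM\bt\NN)^0_{L_\EE}.$$

\begin{thm}[\cite{LKW}; see also \cite{DN}]\label{lkw}
The equivalence classes of MMEs of $\EE$ form a finite abelian group $\MM(\EE)$ under $\ot_\EE$, with inverse $\NN\mapsto\ol\NN$. If a pseudounitary braided fusion category $\FF$ with M\"uger center $\EE$ has an MME, then its MMEs form a torsor $\MM(\FF)$ over $\MM(\EE)$ under the same product.
\end{thm}

A pseudounitary nondegenerate category $\MM$ containing $\EE$ is an MME of the centralizer of $\EE$. Hence, for $\NN\in\MM(\EE)$,
\begin{equation}\label{cancel}
\MM\cong(\MM\ot_\EE\NN)\ot_\EE\ol\NN.
\end{equation}

Let $F$ be a finite group and $\Fun(F)$ the regular algebra in $\Rep(F)$. If $\CC$ contains $\Rep(F)$, then $F$ acts on $\BB=\CC^0_{\Fun(F)}$, and the centralizer of $\Rep(F)$ in $\CC$ is the equivariantization $\BB^F$. Every MME of $\Rep(F)$ is equivalent to $\ZZ(\Vect_F^\alpha)$, with its canonical embedding, for a unique $\alpha\in H^3(F,\C^\times)$. Its condensation by $\Fun(F/H)$ is $\ZZ(\Vect_H^{\alpha|_H})$.

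We identify $H^3(F,\C^\times)$ with $H^4(F,\Z)$ by the connecting homomorphism, and fix its sign as follows. Let $F=\langle g\rangle$ have order $n$, let $\chi(g)=e^{2\pi i/n}$, and let $\alpha=a\,c_1(\chi)^2$. Then the canonical twist of a simple object $X$ of $\ZZ(\Vect_F^\alpha)$ of degree $g^{\pm1}$ satisfies
\begin{equation}\label{twist}
\theta_X^{\,n}=e^{2\pi i a/n}.
\end{equation}
For any other ribbon structure this holds up to sign.

\section{Extensions and orbifolds}

A vertex operator algebra is \emph{strongly rational} if it is simple, self-dual, of CFT type, rational and $C_2$-cofinite. Its module category $\CC_V$ is then modular \cite{Hu}. We call $V$ \emph{positive} if, in addition, every irreducible module other than $V$ has positive conformal weight. In that case the categorical dimensions in $\CC_V$ are the Frobenius--Perron dimensions \cite{DJX}. Holomorphic vertex operator algebras are understood to be strongly rational, and lattices to be positive definite.

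\begin{thm}[\cite{HKL,CKM,Mc3}]\label{ext}
Let $U$ be strongly rational.
\begin{enumerate}
\item[\rm(1)] A strongly rational conformal extension $V$ of $U$ is a connected \'etale algebra in $\CC_U$, and $\CC_V\cong(\CC_U)^0_V$.
\item[\rm(2)] If $U$ is positive, then every connected \'etale algebra in $\CC_U$ arises in this way from a positive vertex operator algebra.
\end{enumerate}
\end{thm}

We call a braided fusion category \emph{realizable} if it is braided equivalent to $\CC_U$ for a positive $U$. Deligne products and condensations of realizable categories are realizable.

\begin{thm}[\cite{CM,Ki,Mc1,Mc2,DNR2,Ri}]\label{orb}
Let a finite group $F$ act faithfully on a strongly rational $V$.
\begin{enumerate}
\item[\rm(1)] $V^F$ is strongly rational.
\item[\rm(2)] Taking invariants is a braided equivalence from the $F$-equivariantization of the category of twisted $V$-modules to $\CC_{V^F}$.
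\item[\rm(3)] The functor $X\mapsto(X\ot V)^F$ embeds $\Rep(F)$ in $\CC_{V^F}$, and it sends the algebra $\Fun(F/H)$ to $V^H$.
\end{enumerate}
\end{thm}

The untwisted part of the equivariantization in (2) consists of the $V$-modules with a compatible action of $F$. The action on a tensor product of two such modules is the one for which the universal intertwining operator is equivariant.

We also need spectral flow \cite{Li}. Let $h\in V_1$ satisfy $h_1h=\kappa\one$, and suppose that $h_0$ is semisimple with eigenvalues in $\frac1n\Z$. Then the vector space $V$ carries the structure of an irreducible module $V^{(h)}$ twisted by $e^{2\pi ih_0}$ or its inverse, according to convention. The Virasoro operators act on it by
\begin{equation}\label{flow}
L(m)+h_m+\tfrac12\kappa\,\delta_{m,0}.
\end{equation}

For an even lattice $L$, let $T_L$ be the compact torus of automorphisms $e^{2\pi ih(0)}$ of $V_L$ with $h\in\mathbb R\ot L$. The fixed point subalgebra of a finite subgroup of $T_L$ is $V_{L'}$ for a sublattice $L'$ of finite index.

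\begin{lem}\label{lat}
Let $L$ be an even lattice.
\begin{enumerate}
\item[\rm(1)] $V_L^F$ is positive for every finite group $F$ of automorphisms.
\item[\rm(2)] Every strongly rational conformal extension of $V_L$ is a lattice vertex operator algebra.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Theorem \ref{orb}(2), it is enough to show that $V_L$ is the only irreducible $g$-twisted module, $g\in F$, with a vector of nonpositive weight. The automorphism $g$ normalizes a Cartan subalgebra of the reductive Lie algebra $(V_L)_1$. After conjugation, $g$ is therefore a lift of an isometry $\nu$ of $L$. Let $e^{2\pi it_j}$, $0\le t_j<1$, be the eigenvalues of $\nu$. By the description of the twisted modules in \cite{BK}, their weights are at least $\frac14\sum_jt_j(1-t_j)$, which is positive if $\nu\ne1$. If $\nu=1$, the twisted modules are of the form $V_{L+\lambda}$ with $\lambda\in\Q\ot L$, and the claim is clear.

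(2) The connected \'etale algebras in the pointed category $\CC_{V_L}$ correspond to the isotropic subgroups of $L^\circ/L$, that is, to the even overlattices of $L$.
\end{proof}

\section{Anomalies of finite groups}

In this section and the next, $V$ is strongly rational.

\begin{de}
A \emph{full action} of a compact Lie group $G$ on $V$ is a continuous action by automorphisms, together with a continuous representation of $G$ on every object of $\CC_V$ (the given one on $V$), such that all module maps and all intertwining operators are $G$-equivariant.
\end{de}

If $V$ is holomorphic, every continuous action is full in a unique way. A full action on $V$ and an action on a holomorphic $W$ give a full action on $V\ot W$.

\begin{prop}\label{factor}
Let a finite group $F$ act fully on $V$, and suppose that the action on $V$ itself is faithful. Then $M\mapsto M^F$ embeds $\CC_V$ in $\CC_{V^F}$, and the centralizer of the image is an MME of $\Rep(F)$. If $\omega_V(F)\in H^4(F,\Z)$ is the class of this MME, then
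$$\CC_{V^F}\cong\CC_V\bt\ZZ(\Vect_F^{\omega_V(F)}).$$
\end{prop}

\begin{proof}
A full action makes each $V$-module equivariant, compatibly with tensor products. This defines a braided tensor functor $\CC_V\to(\CC_V)^F$. It is fully faithful because all module maps are equivariant. By Theorem \ref{orb}(2) we obtain the stated embedding, and its image centralizes $\Rep(F)$. Since $\CC_V$ is nondegenerate, $\CC_{V^F}\cong\CC_V\bt\ZZ_F$, where $\ZZ_F$ is the centralizer of the image. The category $\ZZ_F$ is nondegenerate and contains $\Rep(F)$. Its dimension is $|F|^2$, because $\CC_V$ is the condensation of $\CC_{V^F}$ by $\Fun(F)$.
\end{proof}

Let $H$ be a subgroup of $F$. The algebra $V^H=\Fun(F/H)$ lies in $\ZZ_F$, and induction from $V^F$ to $V^H$ sends $M^F$ to $M^H$. So $\ZZ_H$ is the condensation of $\ZZ_F$ by $\Fun(F/H)$, and
\begin{equation}\label{res}
\omega_V(H)=\omega_V(F)|_H.
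\end{equation}
If $F'$ acts faithfully on a holomorphic $W$, then $(V\ot W)^{F\times F'}=V^F\ot W^{F'}$. Hence
\begin{equation}\label{prod}
\omega_{V\ot W}(F\times F')=\mathrm{pr}_1^*\,\omega_V(F)+\mathrm{pr}_2^*\,\omega_W(F').
\end{equation}
Restricting to the diagonal, we see that anomalies add in tensor products.

For a full action which need not be faithful, choose a holomorphic $W$ with a faithful action of $F$, for instance a permutation action on a tensor power of $V_{E_8}$. Define the \emph{anomaly} by
$$\omega_V(F)=\omega_{V\ot W}(F)-\omega_W(F).$$
By additivity this is independent of $W$, it agrees with the previous definition for faithful actions, and it is again additive.

\begin{lem}\label{nat}
\begin{enumerate}
\item[\rm(1)] If a finite group $H$ acts through a homomorphism $\phi:H\to F$, then $\omega_V(H)=\phi^*\omega_V(F)$.
\item[\rm(2)] Let $G$ act fully on $V$, let $F\subset G$ be finite, and let $g\in G$. Then $\omega_V(F)$ is the pullback of $\omega_V(gFg^{-1})$ under conjugation by $g$.
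\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose holomorphic $W$ and $W'$ with faithful actions of $F$ and $H$. Apply \eqref{res} and \eqref{prod} to the embedding $(\phi,\mathrm{id}):H\to F\times H$. This gives
$$\omega_{V\ot W\ot W'}(H)=\phi^*\omega_{V\ot W}(F)+\omega_{W'}(H).$$
The same identity holds with $V$ omitted. Subtract one from the other.

(2) The action of $g$ on $V$ and on its modules is an isomorphism between the two full actions of $F$ in question.
\end{proof}

The next proposition is the gauging of a normal subgroup, as in \cite{EG}.

\begin{prop}\label{gauge}
Let $\pi:\Gamma\to F$ be a surjection of finite groups with kernel $N$, and let $\alpha\in H^4(F,\Z)$. Suppose that $\Gamma$ acts faithfully, with anomaly $\pi^*\alpha$, on a holomorphic lattice vertex operator algebra $W$. Then $W^N$ has a holomorphic conformal extension $V$ to which the action of $F$ extends with anomaly $\alpha$.
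\end{prop}

\begin{proof}
Represent $\alpha$ by a normalized $3$-cocycle, and put $\mathcal A=\Vect_\Gamma^{\pi^*\alpha}$. Then $W^\Gamma$ is positive by Lemma \ref{lat}, and $\CC_{W^\Gamma}\cong\ZZ(\mathcal A)$. The cocycle $\pi^*\alpha$ takes the value $1$ whenever one argument lies in $N$. Hence the group algebra $A=\C[N]$, with the half-braiding given by conjugation, is a connected \'etale algebra in $\ZZ(\mathcal A)$, and $\mathcal A_A\cong\Vect_F^\alpha$. By Schauenburg's theorem \cite{Sc},
$$\ZZ(\mathcal A)_A^0\cong\ZZ(\mathcal A_A)\cong\ZZ(\Vect_F^\alpha).$$
An object $X$ of $\Rep(F)\subset\Rep(\Gamma)$ centralizes $A$, and this equivalence sends $X\ot A$ to $X$ with its canonical half-braiding.

The algebra $R=\Fun(\Gamma/N)$ is $W^N$, and it centralizes $A$. So $R\ot A$ is \'etale, of dimension $|\Gamma|$. It is connected, because its component of degree $1\in\Gamma$ is $R$. By Theorem \ref{ext} it is a holomorphic vertex operator algebra $V$ containing $W^N$. Let $F$ act on $V$ through its action on $R=W^N$. Then $V^F=A$, and
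$$(X\ot V)^F\cong(X\ot R)^F\ot A\cong X\ot A$$
as tensor functors of $X\in\Rep(F)$. Thus $\CC_{V^F}$ is $\ZZ(\Vect_F^\alpha)$ with its canonical embedding.
\end{proof}

\section{The class $k_V$}

Let $G$ be a compact Lie group with identity component $G_0$, complexified Lie algebra $\mathfrak g$ and maximal torus $T$. Let $\mathfrak t\subset\mathfrak g$ be the complexified Lie algebra of $T$, and put
$$\Lambda=\{h\in\mathfrak t\mid\exp(2\pi ih)=1\}.$$
The group $H^4(BT,\Z)$ is the group of integer valued quadratic forms on $\Lambda$. We write $q_k$ for the restriction of $k\in H^4(BG,\Z)$, and call $k$ \emph{positive} if $q_k$ is positive definite. The integral cohomology groups of $BG$ are finitely generated, and the map $k\mapsto q_k$ has finite kernel.

\begin{de}
A full action of $G$ on $V$ is an \emph{action by currents} if there is a $G$-equivariant Lie algebra homomorphism $\iota:\mathfrak g\to V_1$ such that each $x\in\mathfrak g$ acts on every module by $\iota(x)_0$. Its \emph{level} is the bilinear form $\kappa$ defined by $\iota(x)_1\iota(y)=\kappa(x,y)\one$.
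\end{de}

Zero modes of currents commute with module maps, and they act as derivations of intertwining operators. So for connected $G$, a homomorphism $\iota$ gives an action by currents as soon as it integrates to $G$ on each irreducible module. This is automatic if $G$ is simply connected. For finite $G$, every full action is an action by currents.

We need two topological lemmas. The first is standard.

\begin{lem}\label{toral}
Let $P$ be a compact Lie group whose identity component is a torus $T$, and let $T_\infty$ be the torsion subgroup of $T$. There is an increasing sequence of finite subgroups $F_j\subset P$, with union $P_\infty$, such that:
\begin{enumerate}
\item[\rm(1)] $P_\infty\cap T=T_\infty$ and $P_\infty T=P$.
\item[\rm(2)] Every finite subgroup of $P$ is conjugate to a subgroup of some $F_j$.
\item[\rm(3)] $H^*(BP,\Z/n)\cong\varprojlim_jH^*(F_j,\Z/n)$ for every $n\geq1$. In particular, a class in $H^4(BP,\Z)$ which vanishes on every $F_j$ is zero.
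\end{enumerate}
\end{lem}

\begin{proof}
The group $P/T_\infty$ is an extension of a finite group by the $\Q$-vector space $T/T_\infty$. So $T/T_\infty$ has a complement, and every finite subgroup is conjugate into this complement. Let $P_\infty$ be its preimage in $P$. This group is countable and locally finite, which gives (1) and (2).

The homotopy fiber of $BP_\infty\to BP$ is that of $BT_\infty\to BT$, namely $K(\Q\ot\Lambda,1)$. This space is acyclic modulo $n$. So $H^*(BP,\Z/n)=H^*(P_\infty,\Z/n)$. The latter is the stated inverse limit, since the groups $H^i(F_j,\Z/n)$ are finite. Finally, an element of a finitely generated abelian group which is divisible by every $n$ is zero.
\end{proof}

Fix a Weyl chamber, and let $B$ be its stabilizer in the normalizer $N_G(T)$. Then $B\cap G_0=T$ and $BG_0=G$.

\begin{lem}\label{borel}
The restriction $H^4(BG,\Z)\to H^4(BB,\Z)$ is injective.
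\end{lem}

\begin{proof}
Consider the Serre spectral sequence of $BB\to BG$. The fiber $G_0/T$ is connected and has no cohomology in odd degrees. So the only possible nonzero differential into $E^{4,0}$ starts from
$$E_2^{1,2}=H^1(\pi_0G,H^2(G_0/T,\Z)).$$
The group $H^2(G_0/T,\Z)$ has the fundamental weights as a basis, and $\pi_0G$ permutes them. The first cohomology of a finite group with coefficients in a permutation lattice is zero.
\end{proof}

\begin{thm}\label{class}
Let a compact Lie group $G$ act on $V$ by currents of level $\kappa$.
\begin{enumerate}
\item[\rm(1)] There is a unique class $k_V\in H^4(BG,\Z)$ such that $k_V|_F=\omega_V(F)$ for every finite subgroup $F\subset G$.
\item[\rm(2)] We have $q_{k_V}(h)=\frac12\kappa(h,h)$ for $h\in\Lambda$. If $G$ is connected, this identity determines $k_V$.
\end{enumerate}
\end{thm}

\begin{proof}
We first construct the class modulo $n$. Put $P=N_G(T)$. By Lemmas \ref{nat} and \ref{toral}, there is a unique $x_n\in H^4(BP,\Z/n)$ whose restriction to each finite subgroup $F\subset P$ is $\omega_V(F)$ modulo $n$. Let
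$$y_n=\tr(x_n)\in H^4(BG,\Z/n)$$
be its Becker--Gottlieb transfer \cite{BG} along $BP\to BG$. The fiber is $G/P=G_0/N_{G_0}(T)$, which has Euler characteristic $1$.

Let $F$ be any finite subgroup of $G$, and choose a finite $F$-equivariant cell decomposition of $G/P$. The transfer commutes with base change and is additive over cells. So the double coset formula (\cite{Fe}, \cite[Chapter IV]{LMS}) takes the form
$$y_n|_F=\sum_\sigma(-1)^{\dim\sigma}\cor_{F_\sigma}^F(\phi_\sigma^*x_n).$$
Here $\sigma$ runs over representatives of the $F$-orbits of cells, and $F_\sigma$ is the stabilizer of a point $g_\sigma P$ of $\sigma$. The map $\phi_\sigma:F_\sigma\to P$ is $u\mapsto g_\sigma^{-1}ug_\sigma$. By Lemma \ref{nat}, $\phi_\sigma^*x_n$ is the restriction of $\omega_V(F)$ to $F_\sigma$, modulo $n$. Therefore, modulo $n$,
$$y_n|_F=\sum_\sigma(-1)^{\dim\sigma}[F:F_\sigma]\,\omega_V(F)=\chi(G/P)\,\omega_V(F)=\omega_V(F).$$

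The classes $y_n$ are compatible as $n$ varies. They define an element
$$y\in\varprojlim_nH^4(BG,\Z/n)=H^4(BG,\Z)\ot\widehat\Z.$$
Since $H^4(F,\Z)$ embeds in $H^4(F,\Z/|F|)$, we have $y|_F=\omega_V(F)$ for all finite $F$. The restriction of $y$ to $T$ is a quadratic form $q_y:\Lambda\to\widehat\Z$.

Next we compute $q_y$. Fix $h\in\Lambda$, and let $e$ be an even positive integer such that $\theta_M^e=1$ for all irreducible $V$-modules $M$. Let the generator $g$ of $F=\Z/n$ act as $\exp(2\pi ih/n)$. Write its anomaly as $a_n\,c_1(\chi)^2$, as in \eqref{twist}. By Lemma \ref{nat}(1), $a_n\equiv q_y(h)$ modulo $n$. We claim that
\begin{equation}\label{cong}
e\bigl(\tfrac12\kappa(h,h)-a_n\bigr)\in n\Z.
\end{equation}
Both $\kappa(h,h)$ and $a_n$ are additive in tensor products, and the circle acts faithfully on $V_{E_8}$ through a root. Applying the claim to $V\ot V_{E_8}$ and to $V_{E_8}$ and subtracting, we see that it is enough to treat the case where $F$ acts faithfully on $V$.

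In that case, by \eqref{flow}, the weights of $V^{(\iota(h)/n)}$ lie in $\kappa(h,h)/2n^2+\frac1n\Z$. In the factorization of Proposition \ref{factor}, an irreducible $V^F$-submodule of this twisted module has the form $M\bt X$ with $X$ of degree $g^{\pm1}$. The $n$-th power of its twist is
$$e^{\pi i\kappa(h,h)/n}=\pm\,\theta_M^{\,n}\,e^{2\pi ia_n/n}.$$
Raising this to the power $e$ proves \eqref{cong}.

As \eqref{cong} holds for every $n$, we obtain $q_y(h)=\frac12\kappa(h,h)$. This number lies in $\widehat\Z\cap\Q=\Z$, so $y|_T\in H^4(BT,\Z)$. Now $\widehat\Z/\Z$ is a $\Q$-vector space, and $k\mapsto q_k$ has finite kernel. Hence the map
$$H^4(BG,\Z)\ot(\widehat\Z/\Z)\to H^4(BT,\Z)\ot(\widehat\Z/\Z)$$
is injective. It follows that $y\in H^4(BG,\Z)$, and we put $k_V=y$.

A class which vanishes on all finite subgroups vanishes on $B$ by Lemma \ref{toral}(3), and is therefore zero by Lemma \ref{borel}. This proves uniqueness. If $G$ is connected, then $B=T$, and Lemma \ref{borel} gives the last assertion.
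\end{proof}

We call $k_V$ the \emph{anomaly} of the action of $G$. By uniqueness, it commutes with pullback along homomorphisms of compact groups, and it is additive in tensor products with holomorphic algebras.

\begin{coro}\label{inner}
Let a connected compact group $G$ act on a strongly rational $V$ by currents of level $\kappa$. Then there is a unique $k\in H^4(BG,\Z)$ with $q_k(h)=\frac12\kappa(h,h)$. For every finite subgroup $F\subset G$ acting faithfully on $V$, there is a braided equivalence
$$\CC_{V^F}\cong\CC_V\bt\ZZ(\Vect_F^{k|_F}).$$
\end{coro}

\begin{ex}
Let $G$ be simple and simply connected, and let $k_0$ be the positive generator of $H^4(BG,\Z)$. Let $V=L_{\mathfrak g}(\ell,0)$ with $\ell$ a positive integer. Corollary \ref{inner} applies, with $k=\ell k_0$, to every finite subgroup meeting the center trivially. In types $G_2$, $F_4$ and $E_8$ this is every finite subgroup.

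For instance, let $F$ be a finite subgroup of a root subgroup $SU(2)$ of $E_8$. Its anomaly on $V_{E_8}$ generates $H^4(F,\Z)\cong\Z/|F|$. For the quaternion group of order $8$, the cyclic subgroups determine this class only modulo $4$.
\end{ex}

\section{Lattice vertex operator algebras and twisted doubles}

The following lemma is a relative form of the cup product reduction theorem \cite{EM}. The subgroup $Z$ will be needed in Section 8.

\begin{lem}\label{cup}
Let $F$ be a finite group and $Z$ a cyclic central subgroup. Let $\alpha\in H^3(F,\C^\times)$ have trivial restriction to $Z$. Then there is a surjection $\pi:\Gamma\to F$ of finite groups such that $\pi^{-1}(Z)$ is abelian and $\pi^*\alpha$ is trivial.
\end{lem}

\begin{proof}
Put $Q=F/Z$. Choose an exact sequence of $Q$-modules
$$0\to M\to(\Z Q)^d\to\Z Q\to\Z\to0,$$
and let $\chi\in H^2(Q,M)$ be its class. Applying $\Hom(-,\C^\times)$ gives an exact sequence of $F$-modules
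$$0\to\C^\times\to I\to I^d\to M^\vee\to0,$$
where $I$ is coinduced from $Z$. By Shapiro's lemma, the image of $\alpha$ in $H^3(F,I)$ is $\alpha|_Z=0$, and $H^2(F,I^d)=H^2(Z,\C^\times)^d=0$. So $\alpha$ is in the image of the double connecting homomorphism. That is, $\alpha=\chi\cup\xi$ for some $\xi\in H^1(F,M^\vee)$.

Let $m=|F|$ and $N=M/mM$. Since $m\xi=0$ and $M^\vee$ is divisible, $\xi$ comes from a class $\xi'\in H^1(F,\Hom(N,\C^\times))$. Then $\alpha=\chi'\cup\xi'$, where $\chi'\in H^2(Q,N)$ is the reduction of $\chi$. Let $\widetilde Q$ be the extension of $Q$ by $N$ with class $\chi'$, and put $\Gamma=F\times_Q\widetilde Q$. The class $\chi'$ vanishes on $\Gamma$, hence so does $\alpha$. The preimage of $Z$ is $Z\times N$.
\end{proof}

\begin{thm}\label{lattice}
Let $F$ be a finite group and $\alpha\in H^3(F,\C^\times)$.
\begin{enumerate}
\item[\rm(1)] There are an even unimodular lattice $L$ and a faithful action of $F$ on $V_L$ such that $\CC_{V_L^F}\cong\ZZ(\Vect_F^\alpha)$ as minimal modular extensions of $\Rep(F)$.
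\item[\rm(2)] If $Z$ is a cyclic central subgroup on which $\alpha$ is trivial, then the action can be chosen so that $V_L^Z$ is also a lattice vertex operator algebra.
\end{enumerate}
\end{thm}

\begin{proof}
We prove (1) and (2) together, taking $Z=1$ for (1). Let $\pi:\Gamma\to F$ be as in Lemma \ref{cup}, with kernel $N$. Put $A=\pi^{-1}(Z)$ and $Q=\Gamma/A$. Embed the abelian group $A$ in the torus of $V_{E_8}^{\ot r}$, for some $r\ge1$. Then the wreath product $A^Q\rtimes Q$ acts faithfully on $V_{E_8}^{\ot r|Q|}$, and $A^Q$ acts through the torus. By the Kaloujnine--Krasner theorem, $\Gamma$ embeds in this wreath product with $A$ mapping into $A^Q$.

Since $H^4(\Gamma,\Z)$ is finite, a suitable tensor power of this action has trivial anomaly. We obtain a holomorphic lattice vertex operator algebra $W$ with a faithful action of $\Gamma$ of anomaly $0=\pi^*\alpha$, in which $A$ acts through the torus. Proposition \ref{gauge} gives a holomorphic $V\supset W^N$ with a faithful action of $F$ of anomaly $\alpha$. Now
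$$V\supset V^Z\supset(W^N)^Z=W^A,$$
and $W^A$ is a lattice vertex operator algebra. By Lemma \ref{lat}(2), so are $V$ and $V^Z$.
\end{proof}

\section{Realization of positive classes}

Fix a compact Lie group $G$ and a positive class $k\in H^4(BG,\Z)$. We first realize the pullback of $k$ to a finite cover of $G$, and then gauge the kernel.

Let $S$ be the identity component of the center of $G_0$, and let $K$ be the simply connected cover of $[G_0,G_0]$. Complete the chosen torus and chamber to a pinning. Its stabilizer in $G$ meets every component of $G$, and it meets $G_0$ in the center. By Lemma \ref{toral}, this stabilizer contains a finite subgroup $Q$ with $QG_0=G$. So we have a surjection with finite kernel
$$p:\widetilde G=(S\times K)\rtimes Q\to G,$$
where $Q$ acts on $K$ by pinned automorphisms. We may replace $Q$ by any finite group mapping onto it.

\begin{lem}\label{level}
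After such a replacement, there are holomorphic lattice vertex operator algebras $W_S$ and $W_K$ on which $S\rtimes Q$ and $K\rtimes Q$ act by currents, with the following properties. The groups $S$ and $K$ act faithfully, and the quadratic forms of the two anomalies are the restrictions of $q_{p^*k}$.
\end{lem}

\begin{proof}
Let $L_0$ be an even lattice on which $Q$ acts by isometries. By \cite[Theorem 5.5]{GH}, $L_0$ is a primitive sublattice of an even unimodular lattice $L$ to which this action extends. The torus $T_L$ and the standard lifts of isometries generate a compact group $N_L\subset\Aut(V_L)$, which is an extension of $O(L)$ by $T_L$.

For $S$, let $L_0$ be the cocharacter lattice of $S$, with $(h,h)=2q_{p^*k}(h)$. Then $S$ is a subtorus of $T_L$. By Lemma \ref{toral}, the group $Q\times_{O(L)}N_L$ has a finite subgroup mapping onto $Q$. Replace $Q$ by this subgroup and put $W_S=V_L$.

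For $K$, write $K=\prod K_i$ with $K_i$ simple. The restriction of $q_{p^*k}$ is the orthogonal sum of positive integer multiples $\ell_i$ of the basic forms. If $K_i$ is simply laced, let $R_i$ be its root lattice. If it has type $B_n$, $C_n$, $F_4$ or $G_2$, let $R_i$ be $D_{n+1}$, $A_{2n-1}$, $E_6$ or $D_4$, respectively. In each case $K_i$ embeds with Dynkin index one in the simply connected compact group with root lattice $R_i$.

Put $L_0=\bigoplus R_i^{\ell_i}$, and let $K'$ be the simply connected compact group with this root lattice. The action of $Q$ on $K$ extends to a pinned action on $K'$ for which the diagonal embedding $K\to K'$ is equivariant. Here we use that a simple factor which is not simply laced has no diagram automorphisms. The group $K'$ acts on $V_L$ by currents of level one. It acts faithfully, because $L_0$ is primitive in $L$.

A lift $\hat g\in N_L$ of $g\in Q$ permutes the simple root vectors of $K'$ up to scalars of absolute value one. These scalars can be removed by an element of $T_L$. So the pairs $(g,\hat g)$ for which $\hat g$ permutes the simple root vectors form a closed subgroup of $Q\times_{O(L)}N_L$ mapping onto $Q$. Replace $Q$ once more by a finite subgroup of this group which maps onto it, and put $W_K=V_L$.
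\end{proof}

\begin{lem}\label{cover}
There are a surjection $\pi:\widetilde G\to G$ with finite kernel and a holomorphic lattice vertex operator algebra $W$ on which $\widetilde G$ acts faithfully by currents with anomaly $\pi^*k$.
\end{lem}

\begin{proof}
Let $r=|Q|$. Let $\mu$ be the endomorphism of $\widetilde G$ which is $s\mapsto s^r$ on $S$ and the identity on $K$ and $Q$. Put
$$J=\{x\in H^4(B\widetilde G,\Z)\mid q_x=0\},$$
and let $I\subset J$ be the image of $H^4(Q,\Z)$.

The space $B(S\times K)$ has no integral cohomology in degrees $1$ and $3$. Its fourth cohomology is detected on a maximal torus, by Lemma \ref{borel}. So the spectral sequence of $B\widetilde G\to BQ$ embeds $J/I$ in $H^2(Q,H^2(BS,\Z))$. This group is killed by $r$, and $\mu^*$ acts on it as multiplication by $r$. Hence
\begin{equation}\label{kill}
rJ\subset I,\qquad\mu^*J\subset I.
\end{equation}

Let $a,b\in H^4(B\widetilde G,\Z)$ be the anomalies of $\widetilde G$ on $W_S$ and $W_K$. Then $\mu^*b=b$. Both $p^*k-a-b$ and $\mu^*a-r^2a$ lie in $J$. Put $\pi=p\mu^2$. By \eqref{kill},
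$$\pi^*k\equiv(\mu^*)^2a+b\equiv r^2\mu^*a+b\equiv r^4a+b\pmod I.$$
So $\pi^*k-r^4a-b$ is the pullback of a class $\beta\in H^4(Q,\Z)$. By Theorem \ref{lattice}, $Q$ acts faithfully with anomaly $\beta$ on a holomorphic lattice vertex operator algebra $W_Q$. Put
$$W=W_S^{\ot r^4}\ot W_K\ot W_Q.$$
The action of $\widetilde G$ on $W$ has anomaly $\pi^*k$. An element acting trivially on $W_Q$ lies in $S\times K$, and this group acts faithfully on the other factors. So the action is faithful.
\end{proof}

\begin{thm}\label{main}
Let $G$ be a compact Lie group and $k\in H^4(BG,\Z)$. The following are equivalent.
\begin{enumerate}
\item[\rm(1)] The class $k$ is positive.
\item[\rm(2)] There is a holomorphic vertex operator algebra $V$ on which $G$ acts faithfully by currents, with $k_V=k$.
\end{enumerate}
For such a $V$ we have $\CC_{V^F}\cong\ZZ(\Vect_F^{k|_F})$ for all finite subgroups $F\subset G$.
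\end{thm}

\begin{proof}
Assume (2), and let $0\neq h\in\Lambda$. The module $V^{(\iota(h))}$ is untwisted and irreducible, so it is isomorphic to $V$. By \eqref{flow} and Theorem \ref{class}, the vector $\one$ has weight $q_k(h)$ in this module. Hence $q_k(h)\ge0$. If $q_k(h)=0$, this vector corresponds to a multiple of the vacuum, so it is killed by $L(-1)+\iota(h)_{-1}$. This says that $\iota(h)=0$, contrary to faithfulness. An integral quadratic form which is positive on all nonzero lattice vectors is positive definite, so (1) holds.

Assume (1). Take $\pi$ and $W$ from Lemma \ref{cover}, and let $N=\ker\pi$. The finite normal subgroup $N$ centralizes the identity component of $\widetilde G$, so it fixes the currents. Thus $G=\widetilde G/N$ acts on $U=W^N$, and its Lie algebra acts through an equivariant homomorphism $\iota:\mathfrak g\to U_1$. This action is faithful, because every irreducible representation of $\widetilde G$ occurs in $W$ \cite{DLM}.

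We first gauge $N$ compatibly with a dense subgroup of $B$. Let $B_\infty=\bigcup F_j$ be as in Lemma \ref{toral}. Apply Proposition \ref{gauge} to $\pi^{-1}(F_j)\to F_j$. For each $j$ we obtain a holomorphic extension of $U$ to which the action of $F_j$ extends with anomaly $k|_{F_j}$. There are only finitely many connected \'etale algebras in $\CC_U$. So one extension $V$ occurs for infinitely many $j$, and hence, by restriction, for all $j$.

The group $D$ of automorphisms of $V$ fixing $U$ pointwise is finite. Therefore the set of actions of $F_j$ on $V$ which extend the action on $U$ and have anomaly $k|_{F_j}$ is finite and nonempty. These sets form an inverse system, whose limit is nonempty. We obtain a homomorphism $\rho:B_\infty\to\Aut(V)$ which extends the action on $U$ and has anomaly $k|_{F_j}$ on every $F_j$.

Next we extend $\rho$ to $G$. The zero modes of $\iota(\mathfrak g)$ integrate to an action $\sigma$ of the universal cover of $G_0$ on $V$. For $h\in\Q\ot\Lambda$, put
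$$d(h)=e^{2\pi i\,\iota(h)_0}\rho(\exp(2\pi ih))^{-1}.$$
This automorphism fixes $U$, so it lies in $D$. The group $\rho(T_\infty)$ fixes $\iota(\mathfrak t)$, and so it commutes with the zero modes of these currents. Hence $d$ is a homomorphism from a divisible group to a finite group, and it is trivial.

Taking $h\in\Lambda$ shows that $\sigma$ factors through $G_0$. Taking general $h$ shows that $\sigma$ and $\rho$ agree on $T_\infty=G_0\cap B_\infty$. By the equivariance of $\iota$,
$$\rho(b)\sigma(x)\rho(b)^{-1}=\sigma(bxb^{-1})\qquad(b\in B_\infty,\ x\in G_0).$$
So $\sigma$ and $\rho$ define an action of $G=G_0B_\infty$ on $V$ by currents. It extends the action on $U$, and is therefore faithful.

Finally, $k_V$ and $k$ agree on every $F_j$. They agree on $B$ by Lemma \ref{toral}(3), and on $G$ by Lemma \ref{borel}. The last assertion of the theorem follows from Proposition \ref{factor} and Theorem \ref{class}.
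\end{proof}

\section{Minimal modular extensions of symmetric fusion categories}

By \cite{De}, a symmetric fusion category is of the form $\EE=\Rep(G,z)$, where $G$ is finite, $z$ is central and $z^2=1$. Extending the notation of \cite{DNR2}, let $\MM_v(\EE)\subset\MM(\EE)$ be the set of classes of realizable MMEs.

Suppose that $z\neq1$ and that $\CC_U$ is an MME of $\EE$, with $U$ positive. The regular algebra $\Fun(G)$ is a commutative superalgebra in $\EE$. It defines a vertex operator superalgebra $V$ extending $U$ \cite{CKM}. The group $G$ acts on $V$, the element $z$ acts as the parity, and $V^G=U$. The even part $V_{\bar0}$ is the extension of $U$ by $\Fun(G/\langle z\rangle)$. Its module category has dimension $4$, which is to say that the superalgebra $V$ is holomorphic. We say that $V$ \emph{realizes} the given MME.

\begin{thm}\label{super}
Let $\EE=\Rep(G,z)$ be any symmetric fusion category.
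\begin{enumerate}
\item[\rm(1)] $\MM_v(\EE)=\MM(\EE)$. In particular, if $z\ne1$, every MME of $\EE$ is equivalent to $\CC_{V^G}$ for a holomorphic vertex operator superalgebra $V$.
\item[\rm(2)] If $z\neq1$ and $\langle z\rangle$ is a direct factor of $G$, then $V$ can be taken to be the superalgebra of an odd unimodular lattice, tensored with at most one free fermion.
\end{enumerate}
\end{thm}

\begin{proof}
(1) For $z=1$ this follows from Theorem \ref{lattice} and Lemma \ref{lat}. Assume that $z\neq1$. Put $Q=G/\langle z\rangle$ and $\TT=\Rep(Q)\subset\EE$. Let $\MM$ be an MME of $\EE$. It is pseudounitary, because its dimension is an integer.

The category $\BB=\MM^0_{\Fun(Q)}$ is one of the sixteen MMEs of $\sVec$, and the action of $Q$ on it fixes the fermion $f$. Eight of these categories are of Ising type. The other eight are pointed, and they are the module categories of $V_{D_n}$ for $9\le n\le16$, with $f$ the vector module; see \cite{DGNO,DNR1}. The pointed ones are those whose multiplicative central charge $\xi$ satisfies $\xi^8=1$.

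\emph{Case 1: $\BB\cong\CC_{V_{D_n}}$ is pointed.} The group $Q$ permutes the two half-spin modules through a homomorphism $\epsilon:Q\to\Z/2$. The algebra $V_{D_n}$ is the even part of the superalgebra of $2n$ free fermions, and changing the sign of one fermion exchanges the half-spin modules. Let $Q$ act on the fermions through $\epsilon$ and this sign change. Choose a holomorphic lattice vertex operator algebra $W$ with a faithful action of $Q$, and put
$$U_0=V_{D_n}\ot W,\qquad\NN=\CC_{U_0^Q}.$$
By Lemma \ref{lat}, $\NN$ is realizable. It contains $\TT$. Its condensation by $\Fun(Q)$ is $\BB$, with the same action of $Q$ on simple objects as for $\MM$.

Consider $\PP=\MM\ot_\TT\ol\NN$. It has dimension $16|Q|^2$, and its condensation by $\Fun(Q)$ is $\BB\bt\ol\BB$ with the diagonal action of $Q$. The objects $X\bt X$, for $X$ simple in $\BB$, span a $Q$-stable Tannakian subcategory of dimension $4$. Its equivariantization is a Tannakian subcategory of $\PP$ of dimension $4|Q|$. Thus $\PP$ is an MME of a Tannakian category, and it is realizable by Theorem \ref{lattice}.

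We now recover $\MM$ from $\PP$ and $\NN$. Let $\FF$ be the centralizer of $\TT$ in $\NN$. In $\mathcal X=\MM\bt\ol\NN\bt\NN$, consider the connected \'etale algebras
$$A_1=L_\TT\bt\one,\qquad A_2=\one\bt L_\FF.$$
They centralize each other, because $\TT$ centralizes $\FF$. Their product $A=A_1\ot A_2$ is connected, as one sees from the first and third factors. So $A$ is a connected \'etale algebra containing $A_1$ and $A_2$.

Condensing $A_1$ first shows that $\mathcal X_A^0$ is a condensation of $\PP\bt\NN$. Hence it is realizable. Condensing $A_2$ first shows that
$$\mathcal X_A^0\cong\MM\ot_\TT\KK,\qquad\KK=(\ol\NN\bt\NN)^0_{L_\FF},$$
where $\TT$ embeds in $\KK$ by $X\mapsto(X\bt\one)\ot L_\FF$. The dimension of $\KK$ is $(\FPdim\NN/\FPdim\FF)^2=|Q|^2$. So $\KK$ and $\ol\KK$ are MMEs of $\TT$, and $\ol\KK$ is realizable by Theorem \ref{lattice}. By \eqref{cancel}, $\MM$ is realizable.

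\emph{Case 2: $\BB$ is of Ising type.} Let $\sigma$ be its noninvertible simple object. It is fixed by $Q$ up to isomorphism, and each isomorphism $g(\sigma)\cong\sigma$ is unique up to a scalar. These scalars cancel on the Frobenius algebra $\sigma\ot\sigma^*=\one\oplus f$, which is therefore a $Q$-equivariant algebra. Thus $f$ has an equivariant structure for which the isomorphism $f\ot f\to\one$ is equivariant. This gives an invertible odd object $\psi\in\EE$ of order two, which spans a subcategory $\Ss\cong\sVec$.

Let $\II=\CC_{L(1/2,0)}$, and put $\MM_1=\MM\ot_\Ss\ol\II$. This category contains the centralizer of $\Ss$ in $\MM$, hence contains $\EE$, and it has the same dimension as $\MM$. So it is an MME of $\EE$. The multiplicative central charge is unchanged by condensation. Hence $\xi(\MM_1)=\xi(\BB)e^{-2\pi i/16}$, which is an eighth root of unity. By Case 1, $\MM_1$ is realizable. By \eqref{cancel}, so is $\MM\cong\MM_1\ot_\Ss\II$.

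(2) In Case 2, suppose that $V'$ realizes $\MM_1$. Then $\MM$ is realized by the tensor product of $V'$ and one free fermion, on which $G$ acts by the character $\psi$. So it is enough to treat Case 1.

We now have $\EE=\TT\bt\sVec$. The group $Q\times\langle z\rangle$ acts on the tensor product of $W$ and the $2n$ fermions, with fixed point subalgebra $U_0^Q$. So $\NN$ is an MME of $\EE$. Put $\PP_1=\MM\ot_\EE\ol\NN$. Its condensation by $\Fun(Q)$ is
$$\BB\ot_{\sVec}\ol\BB\cong\ZZ(\Vect_{\Z/2}).$$
In this category the objects $X\bt X$ span a $Q$-stable Tannakian subcategory of dimension $2$. Its equivariantization is $\Rep(\Gamma)$, where $\Gamma$ is an extension of $Q$ by a central subgroup $Z$ of order two. Hence $\PP_1\cong\ZZ(\Vect_\Gamma^\alpha)$, and the displayed equivalence shows that $\alpha|_Z$ is trivial.

By Theorem \ref{lattice}(2), $\PP_1\cong\CC_{V_L^\Gamma}$ with $V_L^Z$ a lattice vertex operator algebra. The extension of $V_L^\Gamma\ot U_0^Q$ by $L_\EE$ has module category $\PP_1\ot_\EE\NN\cong\MM$. Let $V$ be the corresponding superalgebra. Its even part is the extension of $V_L^\Gamma\ot U_0^Q$ by $(\Fun(Q)\bt\one)\ot L_\EE$. This algebra contains
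$$(\Fun(Q)\bt\one)\ot L_\TT\cong\Fun(Q)\bt\Fun(Q),$$
which is the lattice vertex operator algebra $V_L^Z\ot U_0$. By Lemma \ref{lat}(2), $V_{\bar0}$ is the algebra of an even lattice, whose determinant is $4$. The odd part of $V$ is a simple current of order two and of weight in $\frac12+\Z$. So $V$ is the superalgebra of an odd unimodular lattice.
\end{proof}

\begin{coro}
Let $\FF$ be a braided fusion category with arbitrary M\"uger center. If one MME of $\FF$ is realizable, then every MME of $\FF$ is realizable.
\end{coro}

\begin{proof}
Let $\EE$ be the M\"uger center of $\FF$, and let $\MM$ be a realizable MME. Then $\FF$ is pseudounitary. By Theorem \ref{lkw}, every MME of $\FF$ has the form $\MM\ot_\EE\NN$ with $\NN\in\MM(\EE)$. This is a condensation of $\MM\bt\NN$, which is realizable by Theorem \ref{super}.
\end{proof}

\end{document}
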